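\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newproof{proof}{Proof}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{frontmatter}
\title{On the $L^2$ harmonic forms of quasi-fibered boundary metrics and of manifolds with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

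\begin{abstract}
In this paper, we show that the space of $L^2$ harmonic forms is finite dimensional for every quasi-fibered boundary metric and for every $b$-metric on a compact manifold with corners. We identify this space topologically, with no restriction on the depth or on the fibers. The answer is a refinement of intersection cohomology indexed by products of iterated logarithms. The logarithms cannot be omitted from depth three on.
\end{abstract}
\end{frontmatter}

\section{Introduction}
In this paper, we compute the null space of the Hodge--de Rham operator on a large class of Lie manifolds with polynomial growth, on which this operator is not Fredholm.

Our starting point is the work of So \cite{So} on uniformly degenerate boundary groupoids with polynomial growth. Assuming an extension property, So describes the null space and the generalized inverse of an elliptic operator whose restrictions to the singular strata are invertible. He also proposes to allow strata that are fibered over a base.

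The main geometric examples with fibered strata are the quasi-fibered boundary (QFB) metrics of Conlon, Degeratu and Rochon \cite{CDR}. They include the quasi-asymptotically conical metrics of \cite{DM} and the quasi-ALE metrics of Joyce \cite{Joyce}. Their $\mathbf s$-fibers at infinity are products $\bbR^b\times Z$, where $Z$ has smaller depth. On the top stratum $Z$ is closed, so $d+d^*$ is never invertible there. The same happens for $b$-metrics on manifolds with corners. It is then not even clear that the space $L^2\cH^q(X)$ of $L^2$ harmonic $q$-forms is finite dimensional.

In depth one the answer is known. Atiyah, Patodi and Singer \cite{APS} treated cylindrical ends. Hausel, Hunsicker and Mazzeo \cite{HHM} treated all fibered boundary and fibered cusp metrics. They identified $L^2\cH^q(X)$ with the image of a map between two intersection cohomology groups of the space $\hat X$ obtained by collapsing the fibers at infinity. In depth two there are results of Hassell, Mazzeo and Melrose \cite{HMM} and M\"uller \cite{Muller} for corners, and of Carron \cite{Carron} for quasi-ALE metrics.

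The work closest to ours is that of Kottke and Rochon \cite{KR1,KR2}. They construct a full pseudo-differential calculus for QFB metrics. Under vanishing conditions on the links, they use it to show that $L^2$ harmonic forms decay by an extra power of the distance. This gives $L^2\cH^*$ for several classes of metrics, among them Hilbert schemes of points on $\bbC^2$; see \cite{DR} for quiver varieties. To our knowledge, neither finite dimensionality nor a formula was known in general.

Our main objective is to treat the general case. Both classes of metrics have \emph{iterated conical ends} (Definition \ref{Ends}). Such a manifold $X$ has a radial function $r$ and a stratified compactification $\hat X=X\sqcup L$. For $a\in\bbR$ consider the complex
$$W_a^q=\{\omega:\ r^{q-a}\omega\in L^2\Omega^q,\ \ r^{q+1-a}d\omega\in L^2\Omega^{q+1}\}.$$
Write $\log_i$ for the $i$-fold logarithm. To each monomial $m=R^{a_0}(\log_1R)^{a_1}(\log_2R)^{a_2}\cdots$ we attach finite dimensional groups $\IH^q_m(\hat X)$, which depend only on the stratified space $\hat X$. For $m=R^a$ with $a\notin\frac12\bbZ$, they are the intersection cohomology groups for the perversity $S\mapsto\lfloor a-(\dim S+1)/2\rfloor$.

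\begin{thm}\label{Main}
Let $X$ be an $n$-dimensional manifold with iterated conical ends.
\begin{enumerate}
\item[(i)] If $a\notin\frac12\bbZ$, then $H^q(W_a)\cong\IH^q_{R^a}(\hat X)$. Hence $d$ has closed range and a bounded generalized inverse on $W_a$.
\item[(ii)] For every $a\in\bbR$ and every $k$ at least the depth of $X$, the reduced cohomology of $W_a$ in degree $q$ is isomorphic to
$$\im\big(\IH^q_{m_-}(\hat X)\to\IH^q_{m_+}(\hat X)\big),\qquad m_\pm=R^a(\log_1R\cdots\log_kR)^{\pm1/2}.$$
\end{enumerate}
For $a=q$ the group in (ii) is $L^2\cH^q(X,g)$. For $a=n/2$ it is $L^2\cH^q(X,r^{-2}g)$, which covers all quasi-fibered cusp metrics.
\end{thm}

We draw three consequences in Section 5. The formula of \cite{HHM} remains true in depth two. It is false in depth three, where an $L^2$ harmonic form may have no extra polynomial decay. Finally, $L^2\cH^*(X)\cong\im(H_c^*(X)\to H^*(X))$ for quasi-ALE metrics of any depth on dilation equivariant algebraic resolutions of $\bbC^N/G$.

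\subsection{An overview of our approach}
We use no parametrix. We show instead that the de Rham complex of $X$ is equivalent, with uniform bounds, to a finite sum of weighted complexes on a half-line.

In Section 2 we define $\IH_m$ by a variant of Deligne's construction \cite{GM}. As in \cite{Cheeger,ABLMP}, a subspace is chosen in the critical degree at each stratum. Here the choice is dictated by a one-dimensional minimization problem. Logarithmic weight filtrations appear in other settings in \cite{Zucker} and, in iterated form, in \cite{HKKP}.

In Section 3 we introduce sheaves of forms with bounds. Their local study by integration along a half-line follows \cite{Cheeger,HHM,KR2}. At a critical weight their cohomology can be infinite dimensional. For this reason we also use families of forms that live at a single scale $R$.

Section 4 contains the induction. Knowledge of the large annuli of $X$ gives the half-line model. The model determines the large balls of $X$. These balls are in turn the local pieces of the annuli in the next depth.

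Section 5 contains the applications and Section 6 some remarks. The minimization problem is solved in the appendix.

\section{Preliminary definitions}
All forms are real and locally $L^2$, with locally $L^2$ differential. Such forms compute de Rham cohomology, and they are preserved by locally bi-Lipschitz homeomorphisms. The constants in $\lesssim$ and $\approx$ do not depend on the scale.

\subsection{Manifolds with iterated conical ends}
Let $X$ be a Riemannian manifold with a proper Lipschitz function $r:X\to[1,\infty)$. In particular $X$ is complete. Let $\hat X$ be a metrizable compactification of $X$. Suppose that $L=\hat X\setminus X$ is divided into finitely many connected topological manifolds, called strata. The next definition is by induction on the dimension.

\begin{dfn}\label{Ends}
We say that $X$ has \emph{iterated conical ends} if each point of each stratum $S\subset L$ has a neighborhood with a stratum preserving homeomorphism onto
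$$(-\varepsilon,\varepsilon)^{b-1}\times\big([0,\varepsilon)\times\hat Z\big)/\big(\{0\}\times\hat Z\big),\qquad b=\dim S+1,$$
where $Z$ has iterated conical ends, such that the following holds. Write $(w,\sigma,z)$ for the coordinates and put $t=r_Z(z)/\sigma$. Then $X$ corresponds to $\{\sigma>0,\ z\in Z\}$. On this set $r=t$, and the metric is bi-Lipschitz equivalent to
$$dt^2+t^2|dw|^2+g_Z.$$
The \emph{depth} is the largest number of strata of $L$ in a chain ordered by closure.
\end{dfn}

Closed manifolds have depth zero. Since $|dw|+|d\sigma|\lesssim1/r$, every open cover of $\hat X$ has a partition of unity with gradients $O(1/r)$.

\begin{exam}
Let $X$ carry a QFB metric with total boundary defining function $v\le1$. Take $r=1/v$, and obtain $\hat X$ by collapsing the boundary fibrations. The required charts are the local models of \cite[Section 2]{KR2}.
\end{exam}

\begin{exam}
A $b$-metric on a compact manifold with embedded corners is quasi-isometric to the manifold $X$ obtained by attaching $[0,\infty)^b\times F$ to each face $F$ of codimension $b$. Let $r$ be $1$ plus the sum of the cylindrical coordinates. Then $L$ has one open simplex of dimension $b-1$ for each such face. Near that simplex $X$ is a subset of $\bbR^b_y\times Z$, where $Z$ is the completion of $F$. A chart is given by $t=\sum y_i+r_Z$ and $w=y/\sum y_i$.
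\end{exam}

\subsection{Weights and bars}
A \emph{weight} is a finite product $m(R)=R^{a_0}(\log_1R)^{a_1}(\log_2R)^{a_2}\cdots$ with real exponents. We set it equal to $1$ for small $R$, and we put $\deg m=a_0$. Weights are totally ordered: $m\preceq m'$ means $m=O(m')$. We adjoin a least element $0$ and a greatest element $\infty$, of degrees $-\infty$ and $+\infty$. We write $O(1/m)$ for the vector space of germs at infinity of functions $k(R)$ with $km$ bounded, and $O(1/\infty)=0$.

A \emph{persistence module} is a direct system $(H_m)$ indexed by the weights. Suppose that the $H_m$ are finite dimensional, and that finitely many \emph{jumps} divide the weights into intervals $[m_i,m_{i+1})$ on which the system is constant. By the classification of representations of a linear quiver, $(H_m)$ is then a direct sum of \emph{bars}. The bar $[m_1,m_2)$ equals $\bbR$ on that interval and $0$ elsewhere. We allow $m_1=0$ and $m_2=\infty$.

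Given $A\prec B$, put $A_j=A(e^j)$ and $B_j=B(e^j)$. If $A=0$, take $A_0=1$ and $A_j=0$ for $j\ge1$. Define
$$\cE_N(\varphi)=\sum_{j=0}^NA_j\varphi_j^2+\sum_{j=1}^NB_j(\nabla\varphi_j)^2,\qquad M_N=\min_{\varphi_N=1}\cE_N(\varphi),$$
where $\nabla\varphi_j=\varphi_j-\varphi_{j-1}$. If $B=\infty$, only constant $\varphi$ are allowed.

\begin{lem}\label{Ladder}
There is a unique weight $A\#B$ with $M_N\approx(A\#B)(e^N)$. It is nondecreasing in $A$ and in $B$, and $A\preceq A\#B\preceq B$. It is computed as follows.
\begin{enumerate}
\item[(i)] If $\deg A>0$, then $A\#B=A$. If $\deg B<0$, then $A\#B=B$.
\item[(ii)] If $\deg A<0\le\deg B$, then $M_N\approx(1+\sum_{j\le N}1/B_j)^{-1}$.
\item[(iii)] If $\deg A=0<\deg B$, then $M_N\approx\sum_{j\le N}A_j$.
\item[(iv)] If $\deg A=\deg B=0$, regard $A$ and $B$ as weights in the variable $x=\log R$. If $x^2A\succeq B$, then $A\#B=\sqrt{AB}$. Otherwise $A\#B=(xA)\#(B/x)$, computed in the variable $x$.
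\end{enumerate}
In cases (ii)--(iv), $\deg(A\#B)=0$. If $A$ and $B$ involve no logarithm beyond $\log_k$, then $A\#B$ involves none beyond $\log_{k+1}$. The minimizer is $\varphi_j=u_j/u_N$, where
\begin{equation}\label{Min}
u_0=1,\qquad u_j/u_{j-1}=1+M_{j-1}/B_j.
\end{equation}
\end{lem}
The proof is given in the appendix. We extend $u$ to $[0,\infty)$ by linear interpolation.

We shall also use two discrete Hardy inequalities. For a weight $W$, put $W_j=W(e^j)$. Then, uniformly in $N$,
\begin{equation}\label{Hardy}
\sum_{j\le N}W_j(\varphi_j-\varphi_*)^2\lesssim\sum_{j\le N}W_j(\nabla\varphi_j)^2,\qquad
\varphi_*=\begin{cases}\varphi_N&\text{if }\deg W>0,\\ \varphi_0&\text{if }\deg W<0.\end{cases}
\end{equation}
Indeed, in each case the weighted summation operator has a geometrically decaying kernel.

\subsection{Intersection cohomology with logarithmic weights}
We define a direct system of complexes of sheaves $\cF_m$ on $\hat X$. On $X$ we take the constant sheaf $\bbR$. We then add the strata in order of decreasing dimension.

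Suppose that $\cF_m$ is defined on an open set $U$. Let $S$ be the next stratum, of dimension $b-1$, and let $j:U\to U\cup S$ be the inclusion. Realize $\bR j_*$ by the Godement resolution. The sheaves $H^q_m=\bR^qj_*\cF_m|_S$ form a persistence module of local systems. For a bar $[m_1,m_2)$ of a stalk, put
\begin{equation}\label{Shorten}
\tilde m=\nu\cdot\big((m_1/\nu)^2\,\#\,(m_2/\nu)^2\big)^{1/2},\qquad\nu=R^{q+b/2}.
\end{equation}
Let $T^q_m\subset H^q_m$ be the submodule obtained by shortening each bar $[m_1,m_2)$ to $[\tilde m,m_2)$.

Since $\#$ is monotone, $T_m^q$ is the sum of the spaces
$$\im(H^q_{m_1}\to H^q_m)\cap\ker(H^q_m\to H^q_{m_2})$$
over all $m_1\preceq m\prec m_2$ with $\tilde m\preceq m$. Here $H^q_0$ is the value for small weights and $H^q_\infty=0$. Thus $T^q_m$ does not depend on the decomposition into bars, and it is a local system.

Put $c=\deg m-b/2$. By Lemma \ref{Ladder}, $T^q_m=H^q_m$ for $q<c$, and $T^q_m=0$ for $q>c$. We extend $\cF_m$ by truncating $\bR j_*\cF_m$ over $S$ only. There we keep all cochains of degree less than $\lfloor c\rfloor$, and the cocycles of degree $\lfloor c\rfloor$ with class in $T_m$. Then
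$$\cH^q(\cF_m)|_S=T^q_m\quad\text{for all }q.$$

\begin{dfn}
We put $\IH^q_m(\hat X)=H^q(\hat X;\cF_m)$.
\end{dfn}

The finiteness used in this construction follows by induction. In a chart with $S$ removed, $\cF_m$ is the pull-back of the complex $\cF_{mR^{-b/2}}$ on $\hat Z$. Hence $H^q_m$ is locally constant with stalk $\IH^q_{mR^{-b/2}}(\hat Z)$. So $\cF_m$ is cohomologically constructible, and its cohomology on the compact space $\hat X$ is finite dimensional \cite[V.3]{Borel}.

Each stratum adds finitely many jumps $\tilde m$. All jumps have degree in $\frac12\bbZ$. If the depth is $k$, they involve no logarithm beyond $\log_{k-1}$. For small $m$ we have $\IH^*_m(\hat X)=H_c^*(X)$, and for large $m$ we have $\IH^*_m(\hat X)=H^*(X)$.

\section{Forms with bounds}

\subsection{Forms bounded by a weight}
Let $X_R=\{R\le r\le eR\}$. Let $\cL^q_m$ be the sheaf on $\hat X$ of $q$-forms $\omega$ such that each point of $L$ has a neighborhood $V$ with
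$$R^q\|\omega\|_{L^2(V\cap X_R)}+R^{q+1}\|d\omega\|_{L^2(V\cap X_R)}\lesssim m(R).$$
Then $\cL_m$ is a complex of fine sheaves.

\begin{lem}\label{Cone}
Fix a chart at $p\in S$. Put $m'=mR^{-b/2}$ and $c=\deg m'$. Pull-back from $Z$ identifies $H^q(\hat Z;\cL_{m'})$ with $(\bR^qj_*\cL_m)_p$. The attaching map
$$\cH^q(\cL_m)_p\to(\bR^qj_*\cL_m)_p$$
is bijective for $q<c$ and injective for $q<c+1$.
\end{lem}
\begin{proof}
Let $\omega=\alpha'+dv\wedge\beta$ be a form on the product of an interval and a manifold. Let $\vartheta$ be a bump function of integral one on the interval. Put
$$K\omega=\int\vartheta(v_0)\Big(\int_{v_0}^v\beta\Big)dv_0,\qquad P\omega=\int\vartheta(v_0)\alpha'(v_0)\,dv_0.$$
Then $dP=Pd$ and
\begin{equation}\label{Homotopy}
\omega=dK\omega+Kd\omega+P\omega.
\end{equation}
In each variable $w_i$ these operators preserve our bounds. So we may restrict attention to forms pulled back from the variables $\tau=\log t$ and $z$.

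For $\omega=\alpha+d\tau\wedge\beta$ of degree $q$, the bound on $\omega$ reads
$$R^q\|\alpha\|_R+R^{q-1}\|\beta\|_R\lesssim m'(R).$$
Here $\|\cdot\|_R$ is the $L^2$ norm for $d\tau^2+g_Z$ on $\{R\le t\le eR,\ r_Z<\varepsilon t\}$.

Apply (\ref{Homotopy}) in the variable $v=\tau-\log r_Z=-\log\sigma$. Then $\alpha'=\alpha+d\log r_Z\wedge\beta$. Since $|d\log r_Z|\lesssim1/r_Z$, the form $P\omega$ is a global section of $\cL_{m'}$ on $\hat Z$. Away from $S$ the variable $v$ is locally bounded, so $K$ and pull-back preserve the bounds there. This proves the first assertion.

Near $S$, summation over the scales $e^i\lesssim R$ gives
$$\|K\omega\|_R\lesssim\sum_{e^i\lesssim R}m'(e^i)e^{-(q-1)i}\lesssim m'(R)R^{1-q}\qquad\text{if }q-1<c.$$
In the same way, the pull-back of a section of $\cL^i_{m'}$ satisfies the required bound if $i<c$. This gives surjectivity for $q<c$. If $q<c+1$, $d\omega=0$ and $P\omega=d\gamma$, then $K\omega+\gamma$ is a primitive of $\omega$ in $\cL_m$. This gives injectivity.
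\end{proof}

\begin{cor}\label{Extend}
Let $m\preceq m_1$. Over any open subset of $\hat X$, a morphism $\cF_m\to\cL_{m_1}$ or $\cF_m\to\cF_{m_1}$ in the derived category is determined by its restriction to $X$. A morphism $\cF_m\to\cL_m$ over $U$ extends over $U\cup S$ if it sends the stalks of $T_m$ into the image of the attaching map.
\end{cor}
\begin{proof}
Let $i$ be the inclusion of $S$, and let $\mathcal T$ be the target. There is an exact sequence
$$\Hom(i^*\cF_m,i^!\mathcal T)\to\Hom_{U\cup S}(\cF_m,\mathcal T)\to\Hom_U(\cF_m,\mathcal T)\to\Hom(i^*\cF_m,i^!\mathcal T[1]).$$
The cohomology of $i^*\cF_m$ lies in degrees $\le c$. That of $i^!\mathcal T$ lies in degrees $\ge c+1$, by Lemma \ref{Cone} or by construction. So the first group vanishes. The last group vanishes unless $c$ is an integer, and then it equals $\Hom(T^c_m,\cH^{c+1}(i^!\mathcal T))$. The obstruction in this group vanishes under the stated condition.
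\end{proof}

\subsection{Bounded families}
For an open set $V\subset\hat X\times(0,\infty)$, consider families of $q$-forms $\omega_R$ on the sets $\{x\in X:(x,r(x)/R)\in V\}$ such that
\begin{equation}\label{Family}
R^q\|\omega_R\|_{L^2}+R^{q+1}\|d\omega_R\|_{L^2}=O(1).
\end{equation}
No regularity in $R$ is required, and we identify families that agree for large $R$. Let $\cB$ be the associated complex of sheaves. It is fine and is supported on $L\times(0,\infty)$. For a compact interval $I$, its sections near $L\times I$ are the bounded families on annuli slightly larger than $\{r/R\in I\}$.

If $\omega$ is a section of $\cL_m$ and $k\in O(1/m)$, then $k(R)\omega$ is a section of $\cB$. Accordingly, for a persistence module $H$ we put
$$\cR(H)=\Big(\bigoplus_mO(1/m)\otimes H_m\Big)\Big/\sim.$$
For $m\preceq m'$, $k\in O(1/m')$ and $\xi\in H_m$, the relation identifies $k\otimes\xi$ with $k\otimes\xi'$, where $\xi'$ is the image of $\xi$ in $H_{m'}$. The same definition applies to sheaves. For a bar with $m_1\ne0$ we have
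\begin{equation}\label{ReesBar}
\cR([m_1,m_2))=O(1/m_1)/O(1/m_2).
\end{equation}

\begin{lem}\label{Rees}
The functor $\cR$ is exact. It commutes with stalks and with sheaf cohomology on compact spaces.
\end{lem}
\begin{proof}
The space $\bigcup_mO(1/m)$ is the union of its finite dimensional subspaces. Each of these has a basis adapted to the filtration by the $O(1/m)$. A basis element $k$ contributes the direct limit of the $H_m$ over those $m$ with $k\in O(1/m)$. Hence $\cR$ is built from finite sums and filtered direct limits.
\end{proof}

\section{The generalized inverse and the null space}

\begin{dfn}
We say that $X$ has the \emph{comparison property} if the following two conditions hold.
\begin{enumerate}
\item[(C1)] For each $m$, the de Rham isomorphism on $X$ extends to a morphism $\kappa_m:\cF_m\to\cL_m$ in the derived category of $\hat X$.
\item[(C2)] For each compact interval $I\subset(0,\infty)$, the induced map
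$$\cR\big(H^*(L;\cF_\bullet)\big)\to H^*(L\times I;\cB)$$
is bijective.
\end{enumerate}
\end{dfn}
By Corollary \ref{Extend}, the $\kappa_m$ are unique and compatible with one another. So the map in (C2) is defined. In the next two subsections we assume the comparison property. We then prove that it always holds.

\subsection{A model on the half-line}
Decompose each module $\IH^q_\bullet(\hat X)$ into bars. To a bar $[m_1,m_2)$ in degree $q$ we attach a closed $q$-form $f$ on $X$. If $m_2\ne\infty$, we also attach a form $h\in\Gamma(\cL_{m_2})$ with $dh=f$. They are chosen as follows.

If $m_1\ne0$, let $f\in\Gamma(\cL_{m_1})$ represent the image of the generator under $\kappa_{m_1}$. Let $h$ be any primitive in $\Gamma(\cL_{m_2})$.

If $m_1=0$, the generator lies in $H^q_c(X)$, and $f$ is a compactly supported representative. If also $m_2\neq\infty$, the generator is the coboundary of a class in $H^{q-1}(L;\cF_{m_2})$. We then choose $h$ so that its germ along $L$ represents the image of that class, and we take $f=dh$.

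The sequence of the pair $(\hat X,L)$ gives an exact sequence
$$0\to\operatorname{coker}(H^q_c\to\IH^q_\bullet)\to H^q(L;\cF_\bullet)\to\ker(H_c^{q+1}\to\IH^{q+1}_\bullet)\to0.$$
The first term is the sum of the bars with $m_1\ne0$. The last term has one bar $[m_2,\infty)$ for each bar $[0,m_2)$ of degree $q+1$ with $m_2\neq\infty$. It is therefore projective, and the sequence splits.

Give $f$ the weight $m_1$ and $h$ the weight $m_2$. By (\ref{ReesBar}), condition (C2) now takes the following form.
\begin{quote}
$(*)$ Consider the formal sums $\sum k_v(R)v$, where $v$ runs over all the $h$ and over the $f$ with $m_1\ne0$, and $k_v\in O(1/\mathrm{weight}(v))$. They form a complex that maps quasi-isomorphically to $\Gamma(L\times I;\cB)$.
\end{quote}

Put $s=\max(0,\log r-s_0)$, with $s_0$ so large that the compactly supported $f$ are supported in $\{s=0\}$. Let $\Lambda$ be the complex of continuous piecewise linear functions and piecewise constant $1$-forms on $[0,\infty)$, with breaks at the integers. To each bar attach the complex
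$$\Lambda\otimes h\ \oplus\ \Lambda\otimes f,\qquad dh=f.$$
If $m_2=\infty$, we omit the first summand. If $m_1=0$, we replace the second by its quotient $\bbR f$, given by evaluation at $0$.

Let $\cD$ be the direct sum over all bars. Pull-back by $s$ and the wedge product give a chain map $\Phi$ from $\cD$ to the forms on $X$. Without growth conditions $\Phi$ is a quasi-isomorphism, since on both sides the $f$ with $m_2=\infty$ give a basis of the cohomology.

For a $q$-form put
$$|\omega|_j=e^{qj}\|\omega\|_{L^2(j\le s\le j+1)}+e^{(q+1)j}\|d\omega\|_{L^2(j\le s\le j+1)}.$$
For $\lambda\otimes v\in\cD$, let $|\lambda\otimes v|_j$ be the maximum of $|\lambda|$ on $[j,j+1]$ times the weight of $v$ at $e^j$. A compactly supported $f$ has norm $1$ for $j=0$ and norm $0$ otherwise. The map $\Phi$ and the differentials are bounded in these norms, uniformly in $j$.

\begin{prop}\label{Model}
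There are constants $C$ and $l$ with the following property. For $N\le\infty$, every cocycle $\zeta$ of the mapping cone of $\Phi$ over $\{s\le N+l\}$ has a primitive $\eta$ over $\{s\le N\}$ with
$$|\eta|_j\le C\sum_{|i-j|<l}|\zeta|_i.$$
\end{prop}
\begin{proof}
All intervals below have integer endpoints.

First consider intervals $J$ of a fixed length, far from $0$. We claim that a cocycle over the $1$-neighborhood of $J$ has a primitive over $J$, with a uniform bound. If not, there are intervals $J_i\to\infty$ and cocycles of norm one that have no primitive of norm at most $i$. Let $R_i$ be the value of $r$ at the left end of $J_i$. These cocycles form a bounded family along the sequence $R_i$. Restriction to this sequence is passage to a direct summand, so $(*)$ applies. On an interval of fixed length, $\Lambda$ retracts onto the constants by a bounded homotopy. Hence $(*)$ shows that our family has a bounded primitive, which is a contradiction.

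Next let $J=[0,j_0]$, with $j_0$ large and fixed. By the claim, a cocycle over $[0,j_0+6]$ is exact over $[j_0+1,j_0+5]$. Cutting off a primitive there, we extend its restriction to $J$ to a global cocycle. This is exact, because $\Phi$ is a quasi-isomorphism without growth conditions. By the open mapping theorem, a primitive over $J$ can be chosen with a bound.

Finally, cover $[0,\infty)$ by $[0,j_0]$ and by intervals of length $16$, with consecutive overlaps of length $6$. Choose bounded primitives $\eta_i$ over these intervals. By the claim, $\eta_i-\eta_{i+1}=d\xi_i$ on the middle part of each overlap, with $\xi_i$ bounded. Cut off $\xi_i$ on the right, and add its differential to $\eta_{i+1}$. The modified primitives agree on smaller overlaps and define $\eta$.
\end{proof}

\subsection{Large balls}
Let $\cB_0(X)$ be the complex of families satisfying (\ref{Family}) on the balls $\{r\le\varepsilon R\}$, in the direct limit as $\varepsilon\to0$. For a bar $[m_1,m_2)$ of degree $q$ put
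\begin{equation}\label{AB}
A=(m_1/R^q)^2,\quad B=(m_2/R^q)^2,\quad M=A\#B,\quad\tilde m=R^qM^{1/2}.
\end{equation}
With $u$ as in (\ref{Min}), put $f_R=d(u(s)h)/u(\log R)$. If $m_2=\infty$, put $f_R=f$.

\begin{lem}\label{Ball}
The maps $k\mapsto k(R)f_R$ give an isomorphism
$$\bigoplus_{\text{bars of degree }q}O(1/\tilde m)/O(1/m_2)\ \cong\ H^q(\cB_0(X)).$$
\end{lem}
\begin{proof}
Give a cochain $\theta\in\cD^i$ the norm $\|\theta\|^2=\sum_je^{-2ij}|\theta|_j^2$. Define bounded families in $\cD$ by (\ref{Family}).

A bounded cocycle of the mapping cone is a pair $\zeta=(\omega,\theta)$ of degrees $i$ and $i+1$. Since $e^j\lesssim R$ on the ball, we have $\sum_j(R/e^j)^{2i}|\zeta|_j^2=O(1)$. The primitive from Proposition \ref{Model} satisfies the same estimate on a smaller ball. Its components have degrees $i-1$ and $i$, so they satisfy the required bounds. So do their differentials, by the equation $d\eta=\zeta$. We may therefore compute in $\cD$ over $[0,N]$, where $e^N\approx R$, one bar at a time.

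The complex of a bar of degree $q$ has no nonzero cocycle in degree $q-1$.

In degree $q+1$, a cochain has the form $d\varphi\wedge f$. Its squared norm is comparable to $\sum e^{-2j}A_j(\nabla\varphi_j)^2$. Apply (\ref{Hardy}) with $W=A$ if $\deg A>0$, and with $W=R^{-2}A$ otherwise. In both cases the primitive $(\varphi-\varphi_*)f$ has norm $\lesssim R\|d\varphi\wedge f\|$. So there is no cohomology in this degree.

In degree $q$, if $m_2=\infty$, the cocycles are the multiples of $f$. Since $\|f\|^2\approx M_N$, the assertion holds. Otherwise every cocycle is $d(\varphi h)$ for a unique $\varphi$, and
$$\|d(\varphi h)\|^2\approx\cE_N(\varphi),\qquad\|\varphi h\|^2\approx\sum_{j\le N}e^{2j}B_j\varphi_j^2.$$
If $\deg B<0$, then (\ref{Hardy}) with $W=B$ gives $\|\varphi h\|^2\lesssim R^2\cE_N(\varphi)$. The cohomology vanishes, in agreement with $\tilde m=m_2$.

If $\deg B\ge0$, then (\ref{Hardy}) with $W=R^2B$ gives the same inequality whenever $\varphi_N=0$. Hence every class is represented by $\varphi=k\,u/u_N$, where $k=\varphi_N$. This cocycle is bounded exactly when $k\in O(1/\tilde m)$. Its primitive has norm $\approx|k|RB_N^{1/2}$, so it is bounded exactly when $k\in O(1/m_2)$. Finally $u_N\approx u(\log R)$ by (\ref{Min}), so the description is stable as $\varepsilon\to0$.
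\end{proof}

\subsection{The general case}

\begin{thm}\label{Comparison}
Every manifold with iterated conical ends has the comparison property.
\end{thm}
\begin{proof}
The property is trivial for closed manifolds. We argue by induction on the dimension.

Fix a chart at $p\in S$ with fiber $Z$. Take a bar of $\IH^q_\bullet(\hat Z)$, with forms $f,h$ on $Z$ and with the notation (\ref{AB}). By (\ref{Shorten}), it contributes the bar
$$[R^{b/2}\tilde m,\ R^{b/2}m_2)$$
to $\cH^q(\cF_\bullet)_p$. This bar is empty if $\deg B<0$, so assume $\deg B\ge0$. On the chart define
$$\tilde f=d\Big(\frac{u(s(z))}{u(\log t)}\,h\Big),$$
or $\tilde f=f$ if $m_2=\infty$.

We estimate $\tilde f$ on a slice $\{r_Z<\varepsilon t\}$, where $t\approx R$. The component along $Z$ has norm $\lesssim M^{1/2}$, because $u$ is the minimizer. By (\ref{Min}) we have $(u'/u)(\log t)\lesssim M/B$. Also $u$ is nondecreasing, and $h$ has norm $\lesssim RB^{1/2}$ on the slice. So the component along $dt$ has norm $\lesssim(M/B)B^{1/2}\lesssim M^{1/2}$. Hence $\tilde f$ is a closed section of $\cL_{R^{b/2}\tilde m}$ near $p$.

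Away from $S$ the difference $\log t-s(z)$ is locally bounded. There
$$\tilde f-f=d\Big(\Big(\frac{u(s(z))}{u(\log t)}-1\Big)h\Big),$$
and the coefficient of $h$ is $O(M/B)$. So this primitive is a section of $\cL_{R^{b/2}\tilde m}$. Thus the attaching map sends $[\tilde f]$ to $[f]$.

We can now prove (C1). Suppose that $\kappa_m$ has been constructed over $U$. In the chart with $S$ removed, it is the pull-back of the corresponding morphism for $Z$, by the uniqueness in Corollary \ref{Extend}. So it sends the generators of $T_m$ to the classes $[f]$. These lie in the image of the attaching map. By Corollary \ref{Extend}, $\kappa_m$ extends over $S$.

For (C2) we first show that
\begin{equation}\label{Stalk}
\cR(\cH^q(\cF_\bullet)_p)\to\cH^q(\cB)_{(p,\rho)}
\end{equation}
is bijective for all $\rho>0$. We have $\deg\tilde m\ge q$, so the attaching map is injective in degree $q$ at the weight $R^{b/2}\tilde m$. Therefore $\kappa$ sends the generator of the shortened bar to $[\tilde f]$.

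The stalk of $\cB$ is computed on the boxes
$$\{|w_i|<\varepsilon,\ |t/R-\rho|<\varepsilon\}\times\{r_Z<\varepsilon R\}.$$
The first factor is uniformly bi-Lipschitz to a cube of dimension $b$ and side $\approx R$. Apply (\ref{Homotopy}) in the variables $w$ and $t/R$. It shows that pull-back, multiplied by $R^{-b/2}$, is a quasi-isomorphism from $\cB_0(Z)$ to this stalk.

On the box, $\tilde f-f_R$ is the differential of $h$ times a function of size $O(M/B)$. So $k\tilde f$ and $kf_R$ are cohomologous for $k\in O(1/(R^{b/2}\tilde m))$. Lemma \ref{Ball} for $Z$, together with (\ref{ReesBar}), now shows that (\ref{Stalk}) is bijective.

Pull the $\cF_m$ back to the compact space $L\times I$, and apply $\cR$ to their hypercohomology spectral sequences. By Lemma \ref{Rees} the result is a spectral sequence converging to $\cR(H^*(L;\cF_\bullet))$. The morphisms $k\kappa_m$ map it to the spectral sequence of $\cB$. By (\ref{Stalk}) and Lemma \ref{Rees}, this map is an isomorphism on the second page. This proves (C2).
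\end{proof}

\subsection{Proof of Theorem \ref{Main}}
The squared norm of $W_a$ is equivalent to $\sum_je^{-2aj}|\omega|_j^2$. Let $\cD_a\subset\cD$ be defined by the same norm. By Theorem \ref{Comparison} and Proposition \ref{Model}, the cone of $\Phi:\cD_a\to W_a$ is an acyclic complex of Hilbert spaces. It therefore has a bounded contraction. So $\Phi$ induces isomorphisms on cohomology and on reduced cohomology. It remains to treat a single bar $[m_1,m_2)$ of degree $q$.

Suppose that $a\notin\frac12\bbZ$. Then $a$ is not the degree of any jump. By (\ref{Hardy}), the weighted complex $\Lambda\otimes v$ has cohomology $\bbR v$ if the weight of $v$ is $\prec R^a$, and it is acyclic otherwise. So the bar contributes $\bbR f$ if it contains $R^a$, and nothing otherwise. Finite dimensional cohomology implies closed range. This proves (i).

Now let $a$ be arbitrary. There is no cocycle in degree $q-1$. In degree $q+1$, each compactly supported cochain has a compactly supported primitive, so the reduced cohomology vanishes.

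In degree $q$, put $A=(m_1/R^a)^2$ and $B=(m_2/R^a)^2$. The reduced cohomology is the space of $\varphi$ with $\cE_\infty(\varphi)<\infty$, modulo the closure of those with finite support. There are two cases.

Suppose that $\sum1/B_j=\infty$. Then there are finitely supported cutoffs $0\le\chi\le1$ that tend to $1$ and satisfy $\sum B_j(\nabla\chi_j)^2\to0$. We approximate $\varphi$ by bounded truncations and multiply these by $\chi$. This shows that the quotient is zero.

Suppose that $\sum1/B_j<\infty$. Then $\varphi\mapsto\lim_j\varphi_j$ is a continuous functional. If it vanishes on $\varphi$, the finitely supported sequences $\operatorname{sgn}(\varphi)(|\varphi|-\varepsilon)_+$ converge to $\varphi$. The functional is nonzero exactly when $\sum A_j<\infty$.

Thus the bar contributes $\bbR f$ exactly when $\sum A_j$ and $\sum1/B_j$ both converge. The weights $m_1$ and $m_2$ do not involve $\log_k$. By Bertrand's test, the two conditions are equivalent to $m_1\preceq m_-$ and $m_+\prec m_2$. These are the bars that contribute to the image in (ii).

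Cutoffs with gradient $O(1/r)$ show that compactly supported forms are dense in $W_a$. So the reduced cohomology is the space of closed forms in $r^{a-q}L^2$ modulo the closure of $dC_c^\infty$. The space $r^{a-q}L^2\Omega^q$ is the $L^2$ space of $g$ when $a=q$, and of $r^{-2}g$ when $a=n/2$. Both metrics are complete. The last assertions follow from the Kodaira decomposition. \qed

\section{Applications}

\subsection{The formula of Hausel, Hunsicker and Mazzeo}

\begin{cor}\label{Two}
If all strata of $L$ have even dimension, then $L^2\cH^q(X)\cong\IH^q_{R^q}(\hat X)$. If $X$ has depth at most two, then
\begin{equation}\label{Old}
L^2\cH^q(X)\cong\im\big(\IH^q_{R^{q-1/4}}(\hat X)\to\IH^q_{R^{q+1/4}}(\hat X)\big).
\end{equation}
\end{cor}
\begin{proof}
In the first case every $b$ is odd, so no jump has integer degree. In the second case the jumps of the fibers are powers of $R$. By Lemma \ref{Ladder}, the jumps of degree $q$ are then among $R^q$ and $R^q(\log R)^{\pm1/2}$. For $k=2$ these lie strictly between $m_-$ and $m_+$.
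\end{proof}

\begin{prop}\label{Three}
There is a quasi-asymptotically conical $6$-manifold of depth three on which (\ref{Old}) fails for $q=3$. For every metric in its quasi-isometry class, some $L^2$ harmonic $3$-form lies in no space $r^{-\delta}L^2$ with $\delta>0$.
\end{prop}
\begin{proof}
Let $Z=\bbR\times S^1$ be the catenoid, with metric $\cosh^2x\,(dx^2+d\phi^2)$. The product $Z\times Z\times\bbR^2$ is quasi-asymptotically conical of depth three \cite{KR3}. Let $X$ be the double of the complement of a large compact domain in it.

Use polar coordinates $(t,\theta)$ on $\bbR^2$. Let $\chi$ be smooth, equal to $0$ below $-1/4$ and to $1$ above $1/4$. For large $t$ put
$$\omega=d\chi\Big(\frac{x_1}{\log t}\Big)\wedge d\chi\Big(\frac{x_2}{\log t}\Big)\wedge d\theta.$$
Extended by zero, this is a closed form outside a compact set. We pull it back to the double. For fixed $t$, each of the first two factors has squared norm $O(1/\log t)$ on $Z$. Hence
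$$\|\omega\|^2\lesssim\int^\infty\frac{dt}{t(\log t)^2}<\infty.$$

On one end consider the closed, compactly supported forms
$$\gamma_R=d\chi(\log(r/R))\wedge d\phi_1\wedge d\phi_2.$$
They satisfy $\|\gamma_R\|\lesssim\log R$ and $\int\omega\wedge\gamma_R=\pm(2\pi)^3$. The harmonic projection of $\omega$ has the same pairing with $\gamma_R$. So its norm on the support of $\gamma_R$ is $\gtrsim1/\log R$. This proves the second assertion.

The bars counted by the right side of (\ref{Old}) are among those counted in Theorem \ref{Main}. Their forms $f$ have norm $O(R^{-1/4})$ on $X_R$, so their pairings with $\gamma_R$ tend to zero. They therefore span a proper subspace of the reduced cohomology.
\end{proof}

\subsection{Resolutions of cones}
Let $C$ be the open cone over $L$, stratified by its vertex and the sets $S\times(0,\infty)$. Let $\hat C=C\sqcup L$ be the closed cone.

\begin{thm}\label{Resolution}
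Suppose that all strata of $C$ have even dimension. Let $\pi:X\to C$ be a proper map that extends, by the identity of $L$, to a continuous map $\hat X\to\hat C$. Suppose that $\bR\pi_*\bbR$ is a direct sum of shifted middle perversity intersection complexes of local systems on the strata of $C$. Then
$$L^2\cH^q(X)\cong\im\big(H_c^q(X)\to H^q(X)\big)\quad\text{for all }q.$$
\end{thm}
\begin{proof}
Consider a summand given by a local system in degree $i$ on a stratum of $C$ of dimension $b'$. Call $a'=i+b'/2$ its \emph{level}. Along a smaller stratum of dimension $b$, its stalks lie in degrees $<a'-b/2$ and its costalks lie in degrees $>a'-b/2$ \cite{GM}. Here costalk means the functor $i_S^!$ for the stratum. Along its own stratum, both lie in degree $a'-b'/2$.

Let $\iota:X\to\hat X$ be the inclusion. The complex $\bR\iota_*\bbR|_L$ is the restriction of $\bR\pi_*\bbR$ to a cross-section, so it inherits the decomposition. Let $\cF'_m$ be the fiber of the projection from $\bR\iota_*\bbR$ onto the summands on $L$ with $R^{a'}\succ m$. We show that $\cF'_m\cong\cF_m$, one stratum $S$ at a time. Compatibility as $m$ varies follows from Corollary \ref{Extend}.

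Put $a=\deg m$ and $c=a-b/2$. The stalks of $\cF'_m$ along $S$ lie in degrees $\le c$. The costalks of $\bR\iota_*\bbR$ vanish, so those of $\cF'_m$ lie in degrees $\ge c+1$. Hence $\cF'_m$ is a truncation of $\bR j_*\cF'_m$ of the same type as $\cF_m$. It remains to compare the subspaces chosen in degree $c$, when $a$ is an integer.

Let $\cF'_-$ be the value of $\cF'$ just below $R^a$. Let $\cF''$ be obtained from it by adding only the summands of level $a$ that belong to $S$. Then $\cF''=\cF'_-$ on $U$. The complexes $\cF''$ and $\cF'_{R^a}$ have the same stalk cohomology along $S$ in degree $c$. Their costalks lie in degrees $\ge c+2$, so both attaching maps are bijective in degree $c$. Hence $\bR^cj_*\cF'_-\to\bR^cj_*\cF'_{R^a}$ is bijective along $S$.

So no bar in degree $c$ has an endpoint of degree $a$. By Lemma \ref{Ladder}(ii), $T^c_m$ is zero for $m\prec R^a$ and is the whole group for $m\succeq R^a$. This agrees with $\cF'_m$.

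It follows that $\IH^q_m(\hat X)$ is a sum over the summands of $\bR\pi_*\bbR$. A summand contributes its cohomology on $C$ if $R^{a'}\preceq m$, and its compactly supported cohomology otherwise. These are its stalk and costalk at the vertex. Unless the summand is supported at the vertex, they lie in degrees $<a'$ and $>a'$ respectively. So for $\deg m=q$, only the summands at the vertex contribute to $\IH_m^q(\hat X)$. For the same reason these summands make up the image of $H_c^q(X)$ in $H^q(X)$. Now apply Theorem \ref{Main}.
\end{proof}

\begin{cor}
Let $G\subset\mathrm U(N)$ be finite. Let $X\to\bbC^N/G$ be an algebraic local product resolution, in the sense of \cite{Joyce}, that is equivariant for dilations. Then every quasi-ALE metric on $X$ satisfies
$$L^2\cH^*(X)\cong\im\big(H_c^*(X)\to H^*(X)\big).$$
\end{cor}
\begin{proof}
The metric is quasi-asymptotically conical with cone $\bbC^N/G$, stratified by orbit type \cite{DM,CDR}. By the local product structure and equivariance, $\bR\pi_*\bbR$ is constructible for this stratification. The decomposition theorem \cite{BBD} states that, for a proper algebraic map from a smooth variety, $\bR\pi_*\bbR$ is a sum of shifted intersection complexes. So Theorem \ref{Resolution} applies.
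\end{proof}

\section{Concluding remarks}
Proposition \ref{Three} shows that some hypothesis is needed in the decay theorem of \cite{KR1,KR2}. It also constrains any full calculus for non-Fredholm operators on these groupoids. If such a calculus contains the projection onto the $L^2$ harmonic forms, it must allow kernels that improve on $L^2$ by logarithms only.

Our argument uses the bi-Lipschitz invariance of $d$ throughout, so it does not apply to general Dirac operators. It also uses the Euclidean factor in the local model, so it does not cover the boundary groupoids of \cite{So} with non-abelian isotropy. We leave both cases open.

\appendix
\section{Proof of Lemma \ref{Ladder}}
Monotonicity and the inequalities $A_N\le M_N\le A_N+B_N$ are clear from the definition. Minimizing first over $\varphi_0,\dots,\varphi_{N-2}$ gives
$$M_N=A_N+\min_y\big(M_{N-1}y^2+B_N(1-y)^2\big).$$
The minimum is attained at $y=B_N/(B_N+M_{N-1})$. This proves (\ref{Min}).

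Put $\rho_N=1+\sum_{1\le j\le N}1/B_j$. The Cauchy--Schwarz inequality and the test function $\varphi=1$ give
$$\rho_N^{-1}\lesssim M_N\le\sum_{j\le N}A_j.$$
Together with the first inequalities, this proves (i).

In case (ii), $\rho_j$ grows subexponentially, so $\sum A_j\rho_j^2<\infty$. The test function $\varphi_j=\rho_j/\rho_N$ gives $M_N\lesssim\rho_N^{-1}$.

In case (iii), let $\varphi_N=1$. Then $(1-\varphi_j)^2\le\cE_N(\varphi)\sum_{i>j}1/B_i$. Since $\sum_jA_j\sum_{i>j}1/B_i<\infty$, we get $\sum_{j\le N}A_j\lesssim\cE_N(\varphi)$.

The sums in (ii) and (iii) either converge geometrically or are partial sums of Bertrand series. They are therefore comparable to weights of degree zero, with at most one new logarithm.

In case (iv), suppose first that $\lambda=(B_N/A_N)^{1/2}\lesssim N$. Note that $\lambda\to\infty$. Choose a window of length $\approx\lambda$ that ends at $N$ and lies in $[N/2,N]$. On it $A_j\approx A_N$ and $B_j\approx B_N$. A linear cutoff over this window has energy $\approx A_N\lambda+B_N/\lambda\approx(A_NB_N)^{1/2}$. Conversely, any $\varphi$ with $\varphi_N=1$ either stays above $1/2$ on the window or varies by $1/2$ there. In both cases its energy is $\gtrsim(A_NB_N)^{1/2}$.

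Suppose finally that $x^2A\prec B$. Choose integers $0=n_0<\dots<n_k=N$ with $n_i\approx n_i-n_{i-1}\approx e^i$ for $i\ge1$. Put $\psi_i=\varphi_{n_i}$. On the block $[n_{i-1},n_i]$ both weights are comparable to constants, and
$$(\varphi_j-\psi_i)^2\lesssim e^i\sum_{n_{i-1}<l\le n_i}(\nabla\varphi_l)^2.$$
Since $e^{2i}A_{n_i}\lesssim B_{n_i}$, it follows that
$$\sum_ie^iA_{n_i}\psi_i^2+\sum_ie^{-i}B_{n_i}(\nabla\psi_i)^2\lesssim\cE_N(\varphi).$$
The reverse inequality holds when $\varphi$ is linear on each block. The left side is comparable to the energy of the pair $(xA,B/x)$ in the variable $x$. This proves the recursion.

Each use of the recursion removes one logarithm, and case (iv) cannot occur for two distinct powers. So the recursion stops. The assertion on the number of logarithms follows by induction. \qed

\end{document}
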